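\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\begin{document}

\title{Few distinct distances force a rich line or circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

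\begin{abstract}
Erd\H{o}s asked whether $n$ points in the plane which determine only
$O(n/\sqrt{\log n})$ distances must include $n^\eps$ collinear points. The
known lower bound has order $\log n$. We show that such a set has
$\exp((\log n)^{1/2-o(1)})$ points on a line, unless it is approximately
invariant under a large family of rotations about one centre, in which case it
has that many points on a circle. More generally, up to a power of
$\log\log n$, the factor $\log n$ in the Guth--Katz theorem can be replaced by
the logarithm of the largest number of collinear or concyclic points. Both
results come from constructing a large abelian approximate group of isometries
acting on the set. The bound $n^\eps$ remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

For a finite set $P\subseteq\R^2$, let $D(P)$ be the number of distinct
non-zero distances between its points. Sets of $n$ points with
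$D(P)=O(n/\sqrt{\log n})$ are called \textbf{near-optimal}. Erd\H{o}s
\cite{E46} showed that the square grid is near-optimal, and conjectured that no
set has asymptotically fewer distances. This is known up to a factor
$\sqrt{\log n}$:

\begin{fact}[Guth--Katz \cite{GK}]\label{f:GKintro}
There is $c>0$ such that $D(P)\ge cn/\log n$ for every set $P$ of $n\ge2$
points in the plane.
\end{fact}

Much less is known about what near-optimal sets look like. Erd\H{o}s \cite{E86}
asked whether they always have lattice structure. As a first step he proposed
finding a line containing $c\sqrt n$ of the points, or even just $n^\eps$ of
them; see \cite[Problems 2 and 3]{Sheffer}. An argument of Szemer\'edi gives a
line with $\Omega(\sqrt{\log n})$ points, and this was later raised to
$\Omega(\log n)$ (see \cite[\S2]{Sheffer}). To our knowledge, nothing better
has been proved even if circles are allowed as well as lines.

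Related work has gone in other directions. Lund, Sheffer and de Zeeuw \cite{LSZ}
showed that a near-optimal set either has polynomially many points on a line or
circle, or has polynomially many lines with $\Omega(\sqrt{\log n})$ points each.
Upper bounds on the number of collinear or concyclic points are given in
\cite{SZZ,RRS}, and Cartesian products are treated in \cite{Hanson,RN}.
Mansfield and Passant \cite{MP} obtained a polynomially rich line or circle from
a different hypothesis, namely that $P$ spans $O(n^2)$ congruence classes of
triangles.

We replace $\log n$ by a quantity which is almost exponential in
$\sqrt{\log n}$. In all statements below, $c$ and $C$ are positive absolute
constants.

\begin{theorem}[Theorem~\ref{t:nearopt}]\label{t:nearopt_intro}
Let $K\ge1$, let $n$ be sufficiently large in terms of $K$, and let $P$ be a set
of $n$ points with $D(P)\le Kn/\sqrt{\log n}$. Then at least one of the
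following holds.
\begin{enumerate}[(i)]
\item Some line contains at least
\[\exp\Bigl(\frac{c\sqrt{\log n}}{K(\log\log n)^6}\Bigr)\]
points of $P$.
\item There is a family of concentric circles, each containing at least
$\exp(c\sqrt{\log n}/K)$ points of $P$, which together contain at least
$n/(\log n)^C$ points of $P$.
\end{enumerate}
\end{theorem}

This falls short of answering Erd\H{o}s's question in two respects: the bound is
smaller than $n^\eps$, and we do not rule out (ii). Note however that (ii) is
far more restrictive than the existence of one rich circle. It fails for the
square grid, where only $O(n\log n)$ pairs are equidistant from any given point.

The same argument refines Fact~\ref{f:GKintro} for sets without very rich lines
or circles.

\begin{theorem}[Theorem~\ref{t:logM}]\label{t:logM_intro}
Let $n$ be sufficiently large, and let $P$ be a set of $n$ points with at most
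$M$ on any line or circle. Then
\[D(P)\ge\frac{cn}{(\log\log n)^6\,\log(M\log n)}.\]
\end{theorem}

The bounds previously available in this situation were $cn/\log n$ and
$cn/\sqrt M$, the latter by the crossing number method of Sz\'ekely
\cite{Szekely}. Since we may take $M=n$, replacing the last factor in the
denominator by a smaller power of itself would improve Fact~\ref{f:GKintro}.

Both theorems are deduced from our main result, which produces symmetries. By a
\textbf{motion} we mean an orientation-preserving isometry of the plane. The
\textbf{energy} $E(T)$ of a finite subset $T$ of a group is the number of
solutions to $g^{-1}h=g'^{-1}h'$ with $g,h,g',h'\in T$.

\begin{theorem}[Theorem~\ref{t:main}]\label{t:main_intro}
Let $n$ be sufficiently large, and let $P$ be a set of $n$ points with at most
$M$ on any line. Suppose $D(P)\le n/L$, where $L\ge1$. Then there is a set $T$
of motions, consisting either of translations or of rotations about a common
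centre, such that:
\begin{enumerate}[(i)]
\item $|T|\ge e^{cL}M^{-4}(\log n)^{-C}$;
\item $|P\cap tP|\ge n(\log n)^{-C}$ for every $t\in T$;
\item $E(T)\ge|T|^3(\log n)^{-C}$.
\end{enumerate}
\end{theorem}

It follows directly from the estimates of Guth and Katz that many motions $g$
satisfy $|P\cap gP|\ge e^{cL}$. For near-optimal sets this overlap is only
$n^{o(1)}$, and the task is to raise it to almost $n$. To do so we look at the
points of $gP$ which lie \emph{outside} $P$. Since $gP$ has the same distances
as $P$, each such point lies on many of the circles which have their centre in
$P$ and a distance of $P$ as radius. These circles have too few rich
intersection points to accommodate all the copies $gP$, unless some copies
overlap heavily. An extremal argument then improves the overlap to a threshold
which does not depend on how large it was to begin with. In consequence the
motions above that threshold form an approximate group, which must be
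essentially abelian.

The final passage, from a family of maps nearly preserving a set to an abelian
group by way of the quotients $g^{-1}h$, follows a known pattern: see
\cite{Murphy}, \cite[\S5 and Appendix~B]{BZ} and, for motions of the plane,
\cite{MP}. What is new here is that few distances are enough to produce such a
family, and that the approximation constant can be kept polylogarithmic although
the family may have size $n^{o(1)}$.

\subsection{Structure of the paper}
\S\ref{s:prelim} fixes notation and recalls the incidence bounds we use. In
\S\ref{s:degree} we bound the number of points of the plane which lie on many of
the circles just described. \S\ref{s:union} contains the extremal argument.
In \S\ref{s:main} we combine these to prove Theorem~\ref{t:main_intro}.
Finally, \S\ref{s:rich} deduces Theorems~\ref{t:nearopt_intro} and
\ref{t:logM_intro}, together with two further consequences for near-optimal
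sets.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We identify $\R^2$ with $\C$, so that motions are the maps $z\mapsto\rho z+u$
with $|\rho|=1$. If $|p_1-p_2|=|x_1-x_2|\ne0$, then exactly one motion takes
$(p_1,p_2)$ to $(x_1,x_2)$. Pairs and tuples are always ordered.

Throughout, $n$ exceeds a suitable absolute constant, logarithms are natural,
and $\Lambda:=\log n$. We write $X\ll Y$ if $X\le CY$, and $X\lesssim Y$ if
$X\le\Lambda^CY$, for some absolute constant $C$.

\subsection{Setup}\label{ss:setup}
Fix a set $P$ of $n$ points, and let $\Delta$ be its set of non-zero distances.
We assume that $|\Delta|\le n$, and that no line contains more than $M$ points
of $P$.

\begin{definition}
A \textbf{copy} of $P$ is a set $gP$, where $g$ is a motion. We put
\[r(g):=|P\cap gP|,\qquad \Sym(\alpha):=\{g: r(g)\ge\alpha n\}.\]
\end{definition}

Any two distinct points of a copy have their distance in $\Delta$. Note also
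that $r(g)=|\{a\in P:ga\in P\}|$, that $r(g^{-1}h)=|gP\cap hP|$, and that at
most $n^4$ motions have $r(g)\ge2$. The next lemma is the usual closure property
of symmetry sets; compare \cite[Chapter~2]{TV} and \cite{Murphy}.

\begin{lemma}\label{l:CS}
Let $\cH$ be a finite set of motions and $Y\subseteq\R^2$. Suppose $|Y|\le bn$,
and $|gP\cap Y|\ge\beta n$ for all $g\in\cH$. Let $\alpha:=\beta^2/(2b)$. Then
$g^{-1}h\in\Sym(\alpha)$ for at least $\alpha|\cH|^2$ pairs $(g,h)\in\cH^2$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz,
\[\sum_{g,h\in\cH}|gP\cap hP|\ge\sum_{y\in Y}|\{g\in\cH:y\in gP\}|^2
\ge\frac{(\beta n|\cH|)^2}{bn}=2\alpha n|\cH|^2.\]
The terms on the left which are smaller than $\alpha n$ contribute at most
$\alpha n|\cH|^2$, and each other term is at most $n$.
\end{proof}

\subsection{Incidence bounds}
A \emph{regulus} is a doubly ruled quadric surface in $\R^3$. The lines in
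either of its two rulings have Pl\"ucker vectors in a $3$-dimensional subspace
of $\R^6$.

\begin{fact}[Guth--Katz \cite{GK}]\label{f:GK}
Let $X\subseteq\R^2$ be finite with $|X|\ge2$, and let $N\ge2$.
\begin{enumerate}[(i)]
\item For $k\ge2$, the number of motions $g$ with $|X\cap gX|\ge k$ is
$O(|X|^3/k^2)$.
\item The number of $(x_1,\dots,x_4)\in X^4$ with $|x_1-x_2|=|x_3-x_4|\ne0$ is
$O(|X|^3\log|X|)$.
\item Given $N$ lines in $\R^3$, of which $O(\sqrt N)$ lie in any plane, lie in
any regulus, or pass through any point, the number of intersecting pairs is
$O(N^{3/2}\log N)$.
\end{enumerate}
\end{fact}

Here (iii) is obtained by summing over dyadic $k$ their bound $O(N^{3/2}/k^2)$
for the number of points on at least $k$ of the lines.

\begin{fact}[Sz\'ekely \cite{Szekely}]\label{f:cross}
If a multigraph with $v$ vertices, $e$ edges, and edge multiplicities at most
$\mu$ is drawn in the plane with at most $\chi$ crossings, then
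$e\ll\mu v+\mu^{1/3}v^{2/3}\chi^{1/3}$.
\end{fact}

\section{Points of large degree}\label{s:degree}

Let $\cC$ be the set of circles with centre in $P$ and radius in $\Delta$, so
$|\cC|\le n^2$. In this section we give two bounds for the number of rich points
of $\cC$.

\begin{definition}
The \textbf{degree} of a point $y\in\R^2$ is
\[\deg(y):=|\{x\in P:|x-y|\in\Delta\}|,\]
the number of circles of $\cC$ through $y$. For real $k\ge2$ we let
$Y_k:=\{y\in\R^2:\deg(y)\ge k\}$.
\end{definition}

The reason for this definition is that
\begin{equation}\label{e:copy}
\deg(y)\ge r(g)-1\qquad\text{for every }y\in gP,
\end{equation}
since each point of $P\cap gP$ other than $y$ is counted by $\deg(y)$.

The set $Y_k$ is empty if $k>n$. As two circles meet at most twice, we also have
\begin{equation}\label{e:trivial}
|Y_k|\le\frac{2n^4}{k(k-1)}\le\frac{4n^4}{k^2}.
\end{equation}

The first bound is a standard application of Sz\'ekely's method.

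\begin{lemma}\label{l:third}
For $k\ge2$ we have $|Y_k|\ll Mn^4/k^3$. Consequently
\[\sum_{y\in Y_k}\deg(y)^2\ll\frac{Mn^4}{k}\qquad\text{and}\qquad
\sum_{y\in Y_2}\deg(y)^3\ll Mn^4\Lambda.\]
\end{lemma}

\begin{proof}
We may assume $k\le n$. Draw a multigraph on $Y_k$ by taking, on each circle of
$\cC$ which contains at least three points of $Y_k$, the arcs between
consecutive points. It has at least $k|Y_k|-2n^2$ edges and at most $2n^4$
crossings. The edges joining two given vertices come from circles with distinct
centres, and these centres lie on the perpendicular bisector of the two
vertices. So multiplicities are at most $M$, and Fact~\ref{f:cross} gives
\[k|Y_k|\ll n^2+M|Y_k|+M^{1/3}|Y_k|^{2/3}n^{4/3}.\]
If $k/M$ exceeds a suitable absolute constant, the middle term can be absorbed,
and $|Y_k|\ll n^2/k+Mn^4/k^3\ll Mn^4/k^3$. Otherwise the same bound follows from
\eqref{e:trivial}. The two sums are estimated by splitting the degrees into
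dyadic ranges.
\end{proof}

We also need a bound which does not involve $M$, for use when $k$ is close to
$n$. For this we run the Elekes--Sharir--Guth--Katz argument \cite{ES,GK} on a
pair of sets of different sizes, as Mathialagan does in \cite{Mathialagan}.

\begin{lemma}\label{l:fourth}
For $k\ge2$ we have $|Y_k|\ll n^5\Lambda^2/k^4$.
\end{lemma}

\begin{proof}
Write $Y:=Y_k$ and $m:=|Y|$. We may assume $k\le n$ and $m\ge n^3/k^2$. Then
\begin{equation}\label{e:sqrt}
n\le n^2/k\le\sqrt{nm}.
\end{equation}
If $\Gamma$ is a line or a circle, then each point of $Y\cap\Gamma$ lies on at
least $k-1$ circles of $\cC$ other than $\Gamma$, and each of these meets
$\Gamma$ at most twice. Hence
\begin{equation}\label{e:Gamma}
|Y\cap\Gamma|\le\frac{2n^2}{k-1}\le4\sqrt{nm}.
\end{equation}

Let $W$ be the set of $(x,y,x',y')\in(P\times Y)^2$ with
$|x-y|=|x'-y'|\in\Delta$. By Cauchy--Schwarz, $|W|\ge(km)^2/n$. Choose
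$\rho\in\C$ with $|\rho|=1$ such that $x-y\ne\rho(y'-x')$ for all
$(x,y,x',y')\in W$.

For $p,q\in\C$, define a line in $\C\times\R=\R^3$ by
\[\ell(p,q):=\Bigl\{\Bigl(\frac{p+q}2+it\,\frac{q-p}2,\;t\Bigr):t\in\R\Bigr\}.\]
It determines the pair $(p,q)$. The lines $\ell(p,q)$ and $\ell(p',q')$ meet if
and only if
\[(1-it)(p-p')+(1+it)(q-q')=0\]
for some real $t$. As $t$ varies, $-(1-it)/(1+it)$ takes every value of modulus
one except $1$. So the lines meet whenever $|p-p'|=|q-q'|$ and $p-p'\ne q-q'$.
On the other hand, two distinct lines with the same $p$, or with the same $q$,
neither meet nor are parallel.

Let
\[\cL:=\{\ell(x,\rho y):x\in P,\ y\in Y\}\cup\{\ell(y,\rho x):x\in P,\ y\in Y\},\]
so $nm\le|\cL|\le2nm$. Sending $(x,y,x',y')$ to
$(\ell(x,\rho y'),\ell(y,\rho x'))$ maps $W$ injectively to the pairs of
distinct intersecting lines of $\cL$.

\begin{claim}
Only $O(\sqrt{nm})$ lines of $\cL$ lie in any plane, lie in any regulus, or pass
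through any point.
\end{claim}

\begin{proof}
Fixing $x$ in either half of the definition expresses $\cL$ as a union of $2n$
families of pairwise skew lines. By \eqref{e:sqrt}, this deals with planes and
points.

Consider one ruling of a regulus. If it contains at most two lines of each
family, then it contains at most $4n$ lines of $\cL$. Otherwise it contains
three lines of one family, say $\ell(p,q_1),\ell(p,q_2),\ell(p,q_3)$; the case
of a common second argument is symmetric. Computing the direction and moment of
$\ell(p,q)$ shows that, after a fixed invertible linear change of coordinates,
its Pl\"ucker vector is
\[(1,\ p,\ q,\ |q|^2-|p|^2)\in\R\times\C\times\C\times\R.\]
The points $(q_j,|q_j|^2)$ lie on a strictly convex paraboloid, so they are not
collinear, and our three lines have linearly independent Pl\"ucker vectors.
The vector of any $\ell(p',q')$ in the ruling is therefore a linear combination
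of these three, with coefficients summing to $1$. It follows that $p'=p$ and
that $(q',|q'|^2)$ is coplanar with the points $(q_j,|q_j|^2)$. That is, $q'$
lies on the line or circle through $q_1,q_2,q_3$. For lines of $\cL$ we have
$q'\in\rho Y\cup\rho P$, so by \eqref{e:Gamma} there are at most
$4\sqrt{nm}+n$ of them in the ruling.
\end{proof}

By \eqref{e:trivial}, $\log|\cL|\ll\Lambda$. So Fact~\ref{f:GK}(iii) gives
$k^2m^2/n\le|W|\ll(nm)^{3/2}\Lambda$, which rearranges to the stated bound.
\end{proof}

\section{Copies with a small union}\label{s:union}

Suppose that many copies of $P$ fit inside a set of size $Bn$. By
Lemma~\ref{l:CS} we obtain many elements of $\Sym(1/(2B))$. In this section we
use the hypothesis $|\Delta|\le n$ to show that the overlap can be made
independent of $B$, which then affects only the number of motions obtained.

\begin{proposition}\label{p:union}
There is an absolute constant $c_1>0$ such that the following holds with
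$\alpha_0:=c_1\Lambda^{-5}$. Let $B\ge1$, and let $\cG$ be a set of motions with
$r(g)\ge2$ for all $g\in\cG$ and $|\bigcup_{g\in\cG}gP|\le Bn$. Then
\[|\Sym(\alpha_0)|\gtrsim|\cG|/B^3.\]
\end{proposition}

The idea is as follows. A typical point $y$ of the union lies in about a
proportion $1/B$ of the copies. Those copies are contained in the set of points
whose distance to $y$ is in $\Delta\cup\{0\}$, and by Guth--Katz this typically
leaves only about $\sqrt B\,n$ points of the union. So we can replace $B$ by
roughly $\sqrt B$, and repeat. To ensure that $y$ is typical in both senses, we
must be allowed to discard a small part of each copy. We organise this by
maximising a single quantity.

\begin{proof}
Since $\Sym(\alpha_0)$ contains the identity, we may assume $|\cG|\ge B^3$. Let
$U:=\bigcup_{g\in\cG}gP$, and note that $|\cG|\le n^4$ and $|U|\le n^5$. For
$\emptyset\ne\cH\subseteq\cG$ and $Y\subseteq U$, put
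\[\beta(\cH,Y):=\min_{g\in\cH}\frac{|gP\cap Y|}n,\qquad
b(Y):=\max\Bigl(1,\frac{|Y|}n\Bigr),\]
\[\Phi(\cH,Y):=|\cH|\cdot n^{8(\beta(\cH,Y)-1)}\cdot b(Y)^{-3}.\]
Fix a pair $(\cH,Y)$ maximising $\Phi$, and write $\beta,b,\Phi$ for the
corresponding values. Then
\[|\cH|\ge\Phi\ge\Phi(\cG,U)\ge|\cG|/B^3\ge1.\]
Since $|\cH|\le n^4$, the inequality $\Phi\ge1$ also forces $\beta\ge1/2$.

\begin{claim}\label{c:b}
$b\ll\Lambda^5$.
\end{claim}

\begin{proof}
We may assume $b\ge4$, so $|Y|=bn$. For $y\in Y$ let
$\cH_y:=\{g\in\cH:y\in gP\}$. Let $Y^+$ consist of $\lfloor|Y|/2\rfloor$ points
of $Y$ for which $|\cH_y|$ is largest, and let $Y^-:=Y\setminus Y^+$. Then
$b(Y^+)\le b/2$.

Suppose first that $\sum_{y\in Y^-}|\cH_y|\le|\cH|n/(16\Lambda)$. By Markov's
inequality, the set $\cH'$ of $g\in\cH$ with $|gP\cap Y^-|\le n/(8\Lambda)$ has
size at least $|\cH|/2$. As $\beta(\cH',Y^+)\ge\beta-1/(8\Lambda)$, we get
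\[\Phi(\cH',Y^+)\ge\tfrac12\cdot n^{-1/\Lambda}\cdot8\cdot\Phi
=\tfrac4e\,\Phi>\Phi,\]
contrary to maximality. So the sum exceeds $|\cH|n/(16\Lambda)$. Hence some
point $y$ of $Y^-$, and therefore every point $y$ of $Y^+$, satisfies
\begin{equation}\label{e:popular}
|\cH_y|\ge\frac{|\cH|}{16\Lambda b}.
\end{equation}

By Cauchy--Schwarz and Fact~\ref{f:GK}(ii), the number of pairs in $Y^2$ whose
distance lies in $\Delta$ is $O((n|Y|^3\Lambda)^{1/2})$. Since
$|Y^+|\ge|Y|/3$, there is $y\in Y^+$ for which the set
\[Y':=\{y'\in Y:|y-y'|\in\Delta\cup\{0\}\}\]
has $b(Y')\ll(\Lambda b)^{1/2}$. If $g\in\cH_y$ then $gP\cap Y\subseteq Y'$, so
$\beta(\cH_y,Y')\ge\beta$. By maximality and \eqref{e:popular},
\[\Phi\ge\Phi(\cH_y,Y')\gg\frac1{\Lambda b}\cdot\frac{b^3}{(\Lambda b)^{3/2}}
\cdot\Phi=\frac{b^{1/2}}{\Lambda^{5/2}}\,\Phi.\qedhere\]
\end{proof}

By the claim, we can choose $c_1$ so that $\alpha_0\le1/(8b)$. Then
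Lemma~\ref{l:CS} provides $g\in\cH$ such that $g^{-1}h\in\Sym(\alpha_0)$ for at
least $\alpha_0|\cH|\ge\alpha_0|\cG|/B^3$ elements $h\in\cH$.
\end{proof}

We keep this value of $\alpha_0$ from now on. Below it, the symmetry sets grow
only polynomially:

\begin{corollary}\label{c:growth}
If $4/n\le\alpha\le1$, then
$|\Sym(\alpha)|\lesssim\alpha^{-12}\,|\Sym(\alpha_0)|$.
\end{corollary}

\begin{proof}
By \eqref{e:copy}, the copies $gP$ with $g\in\Sym(\alpha)$ are contained in
$Y_{\alpha n/2}$. By Lemma~\ref{l:fourth}, this set has size
$O(\Lambda^2\alpha^{-4}n)$. Now apply Proposition~\ref{p:union}.
\end{proof}

\section{Approximate symmetries}\label{s:main}

We now prove our main result. We continue in the setting of \S\ref{ss:setup},
and assume in addition that $|\Delta|\le n/L$, where $L\ge1$.

\subsection{Repeated triangles}
For a triple $\tau$ of points in the plane whose first two entries are distinct,
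let $\cG(\tau)$ be the set of motions $g$ such that $gP$ contains all the
entries of $\tau$. This set is finite, and $\cG(h\tau)=h\cG(\tau)$ for every
motion $h$.

\begin{lemma}\label{l:triangles}
There are absolute constants $c_0,L_0>0$ such that if $L\ge L_0$, then there are
$\gg n^3/\Lambda$ triples $\tau=(p_1,p_2,p_3)\in P^3$ with $p_1\ne p_2$ and
$|\cG(\tau)|\gg e^{c_0L}/M$.
\end{lemma}

\begin{proof}
For $d\in\Delta$, let $\nu(d)$ be the number of pairs in $P^2$ at distance $d$.
By Fact~\ref{f:GK}(ii), $\sum_d\nu(d)^2\le C_1n^3\Lambda$ for an absolute
constant $C_1$. Call $d$ \emph{light} if $\nu(d)\le4C_1n\Lambda$. The other
distances account for at most $n^2/4$ pairs, so the light distances account for
at least $n^2/2$. By Cauchy--Schwarz, there are at least
$n^4/(4|\Delta|)\ge Ln^3/4$ quadruples $(x_1,x_2,p_1,p_2)\in P^4$ for which
$|x_1-x_2|=|p_1-p_2|$ is light.

Each such quadruple determines the motion $g$ with $gp_1=x_1$ and $gp_2=x_2$,
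and a given $g$ arises from at most $r(g)^2$ quadruples. Let $k:=e^{c_0L}$. By
Fact~\ref{f:GK}(i) and a dyadic decomposition, the motions with $r(g)<k$ account
for $O(n^3\log k)$ quadruples. Choose $c_0$ small enough that this is at most
$Ln^3/8$, and then $L_0\ge8$ large enough that $k\ge4$. At least $n^3$
quadruples remain. Therefore the set
\[\Omega:=\{(x_1,x_2,g,y): r(g)\ge k,\ \ x_1,x_2\in P\cap gP,\ \
|x_1-x_2|\text{ is light},\ \ y\in gP\}\]
has size at least $n^4$.

Consider the projection $(x_1,x_2,g,y)\mapsto(x_1,x_2,y)$ on $\Omega$. By
\eqref{e:copy} we have $y\in Y_{k/2}$. Moreover each $x_j$ is either equal to
$y$ or counted by $\deg(y)$, since $x_j$ and $y$ both lie in $gP$. So by
Lemma~\ref{l:third}, the image has size at most
\[\sum_{y\in Y_{k/2}}(\deg(y)+1)^2\ll\frac{Mn^4}k.\]
Hence at least half of the elements of $\Omega$ lie in fibres of size
$\gg k/M$. For each such element we have $|\cG(x_1,x_2,y)|\gg k/M$, and so the
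triple
\[\tau:=(g^{-1}x_1,\ g^{-1}x_2,\ g^{-1}y)\in P^3\]
also satisfies $|\cG(\tau)|\gg k/M$.

Finally, an element of $\Omega$ is determined by $\tau$ together with
$(x_1,x_2)$. Given $\tau$, there are at most $4C_1n\Lambda$ choices for
$(x_1,x_2)$, because its distance is prescribed and light. So we have found
$\gg n^3/\Lambda$ distinct triples.
\end{proof}

\begin{proposition}\label{p:many}
$|\Sym(\alpha_0)|\gtrsim e^{c_0L}/M^4$.
\end{proposition}

\begin{proof}
This is trivial if $L<L_0$. Otherwise, for each triple $\tau=(p_1,p_2,p_3)$
given by Lemma~\ref{l:triangles}, let
\[N(\tau):=\{y\in\R^2:|y-p_j|\in\Delta\text{ for }j=1,2,3\}.\]
Since $p_1\ne p_2$, we have $N(\tau)\subseteq Y_2$. So by Lemma~\ref{l:third},
\[\sum_\tau|N(\tau)|\le\sum_{y\in Y_2}\deg(y)^3\ll Mn^4\Lambda,\]
and one of these triples has $|N(\tau)|\ll M\Lambda^2n$. Every $g\in\cG(\tau)$
satisfies $r(g)\ge2$ and $gP\subseteq N(\tau)\cup\{p_1,p_2,p_3\}$. We conclude
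by applying Proposition~\ref{p:union} to $\cG(\tau)$, which has size
$\gg e^{c_0L}/M$, with $B\ll M\Lambda^2$.
\end{proof}

\subsection{Passing to an abelian subgroup}
As in \cite{MP}, we regard motions as complex affine maps and use the following
theorem of Petridis, Roche-Newton, Rudnev and Warren.

\begin{fact}[\cite{PRRW}]\label{f:affine}
Let $A$ be a finite set of invertible affine maps $z\mapsto\rho z+u$ of $\C$,
viewed as points $(\rho,u)\in\C^2$. If no complex line contains more than $m$ of
them, then
\[E(A)\ll m^{1/2}|A|^{5/2}+m|A|^2.\]
\end{fact}

Put $\alpha_1:=\alpha_0^2/2$.

\begin{theorem}\label{t:main}
There is a group $H$, equal either to the group of translations or to the group
of rotations about some point, such that the set $T:=H\cap\Sym(\alpha_1)$
satisfies
\[|T|\gtrsim e^{c_0L}/M^4\qquad\text{and}\qquad E(T)\gtrsim|T|^3.\]
\end{theorem}

\begin{proof}
Write $S:=\Sym(\alpha_0)$.

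\begin{claim}\label{c:energy}
If $A\subseteq\Sym(\alpha_1)$ and $|A|\gtrsim|S|$, then $E(A)\gtrsim|A|^3$.
\end{claim}

\begin{proof}
By Lemma~\ref{l:CS} with $Y=P$, there are $\gtrsim|A|^2$ pairs $(g,h)\in A^2$
with $g^{-1}h\in\Sym(\alpha_1^2/2)$. By Corollary~\ref{c:growth},
$|\Sym(\alpha_1^2/2)|\lesssim|S|\lesssim|A|$. The claim follows by
Cauchy--Schwarz.
\end{proof}

In particular $E(S)\gtrsim|S|^3$. By Fact~\ref{f:affine}, some complex line
contains a subset $S_1\subseteq S$ with $|S_1|\gtrsim|S|$. If $\rho$ is constant
on this line, let $H$ be the group of translations. Otherwise the line has an
equation $\rho o+u=o'$ with $o,o'\in\C$. Then every element of $S_1$ takes $o$
to $o'$, and we let $H$ be the group of rotations about $o$. In both cases,
$g^{-1}h\in H$ for all $g,h\in S_1$.

Applying Lemma~\ref{l:CS} to $S_1$ with $Y=P$, we find $g\in S_1$ such that
$g^{-1}h\in\Sym(\alpha_1)$ for at least $\alpha_1|S_1|$ elements $h\in S_1$.
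Thus $|T|\gtrsim|S|$. The two assertions now follow from
Proposition~\ref{p:many} and Claim~\ref{c:energy}.
\end{proof}

\begin{remark}
The parameter $M$ appears in the size of $T$, but not in the bound on its
energy. This is the purpose of Lemma~\ref{l:fourth} and
Proposition~\ref{p:union}. Had we lost a power of $M$ in the energy, the factor
$(\log\log n)^6$ in the next section would become $(\log(M\log n))^6$.
\end{remark}

\section{Rich lines and circles}\label{s:rich}

It remains to convert the set $T$ of Theorem~\ref{t:main} into collinear or
concyclic points. For translations we use the following results of additive
combinatorics, which we state for subsets of $\R^2$.

\begin{fact}\label{f:additive}
Let $A\subseteq\R^2$ be finite and non-empty, and let $R\ge2$.
\begin{enumerate}[(i)]
\item (Balog--Szemer\'edi--Gowers; see \cite[\S2.5]{TV}.) If
$E(A)\ge|A|^3/R$, then there is $A'\subseteq A$ with $|A'|\ge R^{-O(1)}|A|$ and
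$|A'+A'|\le R^{O(1)}|A'|$.
\item (Pl\"unnecke--Ruzsa; see \cite[\S6.5]{TV}.) If $|A+A|\le R|A|$, then
$|3A-2A|\le R^5|A|$.
\item (Sanders \cite[Theorem~1.1]{Sanders}.) If $|A+A|\le R|A|$, then $2A-2A$
contains a proper generalised arithmetic progression of dimension
$O(\log^6R)$ and size at least $\exp(-O(\log^7R))|A|$.
\end{enumerate}
\end{fact}

For $a\in P$, let $T_a:=\{t\in T:ta\in P\}$.

\begin{lemma}\label{l:orbits}
Let $T$ be as in Theorem~\ref{t:main}.
\begin{enumerate}[(i)]
\item At least $\alpha_1n/2$ points $a\in P$ satisfy $|T_a|\ge\alpha_1|T|/2$.
\item If $T$ consists of rotations about $o$, then each such point other than
$o$ lies on a circle with centre $o$ containing at least $\alpha_1|T|/2$ points
of $P$.
\item If $T$ consists of translations, then
$\log|T|\ll(\log\Lambda)^6\log(M\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because
$\sum_{a\in P}|T_a|=\sum_{t\in T}r(t)\ge\alpha_1n|T|$ and $|T_a|\le|T|$. For
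(ii), note that distinct rotations about $o$ take a point $a\ne o$ to distinct
points.

For (iii), identify $T$ with a subset of $\R^2$. By Fact~\ref{f:additive}(i),
there is $T'\subseteq T$ with $|T'|\gtrsim|T|$ and $|T'+T'|\lesssim|T'|$. Since
$\sum_{a\in P}|T_a\cap T'|\ge\alpha_1n|T'|$, there is $a\in P$ for which
$A:=P\cap(a+T')$ has size at least $\alpha_1|T'|$. So $|A|\gtrsim|T|$, and
$|A+A|\le R|A|$ where $R$ is a fixed power of $\Lambda$.

The progression given by Fact~\ref{f:additive}(iii) has dimension at most
$d:=C_2(\log\Lambda)^6$, for a suitable absolute constant $C_2\ge1$. Its longest
side is an arithmetic progression $J\subseteq2A-2A$ with
\[|J|\ge\bigl(\exp(-O((\log\Lambda)^7))\,|A|\bigr)^{1/d}\gtrsim|A|^{1/d}.\]
As $A\subseteq P$, the set $A$ meets at least $|A|/M$ lines parallel to $J$.
Choose one point of $A$ on each of them. The translates of $J$ by these points
are disjoint, so by Fact~\ref{f:additive}(ii),
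\[\frac{|A|\,|J|}M\le|A+J|\le|3A-2A|\le R^5|A|.\]
Thus $|A|^{1/d}\lesssim|J|\lesssim M$, and (iii) follows on taking logarithms.
\end{proof}

\begin{theorem}\label{t:logM}
Let $n$ be sufficiently large, and let $P$ be any set of $n$ points with at most
$M$ on any line or circle. Then
\[D(P)\gg\frac n{(\log\log n)^6\log(M\log n)}.\]
\end{theorem}

\begin{proof}
We may assume $L:=n/D(P)\ge1$. Theorem~\ref{t:main} gives
\[c_0L\le\log|T|+O(\log(M\Lambda)).\]
If $T$ consists of rotations, then $|T|\lesssim M$ by Lemma~\ref{l:orbits}(ii).
If it consists of translations, then Lemma~\ref{l:orbits}(iii) applies. In both
cases $L\ll(\log\Lambda)^6\log(M\Lambda)$.
\end{proof}

For the rest of the paper, $K\ge1$ is fixed, $n$ is sufficiently large in terms
of $K$, and $P$ is a set of $n$ points with $D(P)\le Kn/\sqrt{\log n}$. We put
$L:=\sqrt{\log n}/K$, and let $M$ be the largest number of collinear points of
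$P$.

\begin{theorem}\label{t:nearopt}
Either $\log M\gg L/(\log\log n)^6$, or $\gtrsim n$ points of $P$ lie on
concentric circles which each contain at least $e^{c_0L/4}$ points of $P$.
\end{theorem}

\begin{proof}
We may assume $M\le e^{c_0L/8}$. Then Theorem~\ref{t:main} gives
$|T|\gtrsim e^{c_0L/2}$. Since $L$ grows faster than any power of $\log\Lambda$,
it follows that
\begin{equation}\label{e:Tlarge}
\alpha_1|T|/2\ge e^{c_0L/4}.
\end{equation}
If $T$ consists of rotations, the second alternative holds by
Lemma~\ref{l:orbits}(i) and (ii). If it consists of translations, then
Lemma~\ref{l:orbits}(iii) gives $\log M+\log\Lambda\gg L/(\log\Lambda)^6$, and
the term $\log\Lambda$ is negligible.
\end{proof}

In fact, rich lines and circles pass through almost every point.

\begin{corollary}\label{c:cover}
All but at most $n/\log\log n$ points of $P$ lie on a line or circle containing
at least $\exp(\sqrt{\log n}/(\log\log n)^8)$ points of $P$.
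\end{corollary}

\begin{proof}
Let $P_0$ be the set of points which lie on no such line or circle. Every line
or circle contains fewer than $\exp(\sqrt\Lambda/(\log\Lambda)^8)$ points of
$P_0$. If $|P_0|>n/\log\Lambda$, then Theorem~\ref{t:logM} applied to $P_0$
gives $D(P)\ge D(P_0)\gg n\log\Lambda/\sqrt\Lambda$, which is false for large
$n$.
\end{proof}

The powers of $\log\log n$ can be removed if we admit a third, additive, kind of
structure. This uses the following theorem.

\begin{fact}[Sharir--Solymosi \cite{SS}]\label{f:three}
The number of distinct distances between three non-collinear points and $m$
other points of the plane is $\gg m^{6/11}$.
\end{fact}

\begin{corollary}\label{c:difference}
Either some line or circle contains at least $e^{c_0L/8}$ points of $P$, or
there is $Q\subseteq P$ with $|Q|\gtrsim n$ and $|P-Q|\ll n^{11/6}$. In the
second case, the additive energy of $P$ satisfies $E(P)\gtrsim n^{13/6}$.
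\end{corollary}

\begin{proof}
Suppose the first alternative fails. Then \eqref{e:Tlarge} holds, and $T$
consists of translations by Lemma~\ref{l:orbits}(ii). For each point $a$ given
by Lemma~\ref{l:orbits}(i) we have $|T_a|\ge e^{c_0L/4}\ge4M$. As
$a+T_a\subseteq P$, the set $T_a$ has at most $M$ elements on any line. So it
contains at least $(|T_a|-1)(|T_a|-M)\gtrsim|T|^2$ linearly independent pairs.
By pigeonholing, there are linearly independent $u,u'\in T$ for which
\[Q:=\{a\in P:a+u\in P\text{ and }a+u'\in P\}\]
has size $\gtrsim n$. The distances from a point $p-a\in P-Q$ to the three
non-collinear points $0,u,u'$ are the distances from $p$ to $a,a+u,a+u'$, so
they lie in $\Delta\cup\{0\}$. Hence $|P-Q|\ll n^{11/6}$ by Fact~\ref{f:three}.
Finally, $E(P)\ge|P|^2|Q|^2/|P-Q|$ by Cauchy--Schwarz.
\end{proof}

We end with the question which separates Theorem~\ref{t:nearopt} from a
statement about lines alone.

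\begin{question}
Is there any near-optimal set which satisfies alternative (ii) of
Theorem~\ref{t:nearopt_intro}?
\end{question}

The regular $n$-gon, which has $\lfloor n/2\rfloor$ distances, shows that a
negative answer must use more than $D(P)=O(n)$.

\end{document}
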